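\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\mt}{\mathsf{t}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\title[Arithmetic of finite tensor categories]{Traces on projectives and the arithmetic of finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

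\begin{document}

\begin{abstract}
We prove that a finite tensor category over $\C$ of prime Frobenius--Perron dimension is a pointed fusion category. In particular, quasi-Hopf algebras of prime dimension are semisimple. We also prove that in every finite tensor category over $\C$ the Frobenius--Perron dimensions of objects are cyclotomic integers. Both results were known under a semisimplicity hypothesis. We remove it by using the trace on the ideal of projective objects.
\end{abstract}

\maketitle

\section*{Introduction}

Fusion categories obey strong arithmetic constraints. Two basic ones are due to Etingof, Nikshych and Ostrik \cite{ENO}: Frobenius--Perron dimensions are cyclotomic integers, and a fusion category of prime dimension is pointed. The proofs use the categorical trace in the Drinfeld center. In a finite tensor category which is not semisimple, this trace vanishes on all projective objects and the proofs break down. Here we show that the two statements nevertheless hold for all finite tensor categories over $\C$.

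The question of prime dimension goes back to Hopf algebras. By the theorem of Kac and Zhu \cite{Kac,Zhu}, a Hopf algebra of prime dimension over $\C$ is a group algebra. Its semisimplicity comes from the trace of the squared antipode, an argument which is not available for quasi-Hopf algebras. For these, Etingof \cite{Et2} obtained restrictions on a possible non-semisimple example and excluded small primes. To our knowledge, the case of an arbitrary prime has remained open, and so has cyclotomicity without semisimplicity.

Let $\cC$ be a finite tensor category over $\C$. No braiding, pivotal structure or integrality is assumed. Our main results are the following.
\begin{enumerate}
\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}
\item The Frobenius--Perron dimension of every object of $\cC$ is a cyclotomic integer (Theorem~\ref{T:FP}).
\item If $\FP(\cC)$ is a prime $p$, then $\cC\simeq\mathrm{Vec}_{\Z/p}^{\omega}$ for some $3$-cocycle $\omega$ (Theorem~\ref{T:prime}).
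\end{enumerate}

Our tool is the notion of a one-sided trace on an ideal of a pivotal category, due to Geer, Patureau-Mirand and Virelizier \cite{GPV} and extending \cite{GKP1}. Such a trace evaluates a closed colored graph by cutting open an edge colored in the ideal, and the value does not depend on the edge. We work with the projective ideal in the center of a pivotal cover of $\cC$, and we compare the two ways of cutting a Hopf link to which a third curve has been added. In Section~\ref{S:Hopf} the third curve is parallel to one component. The comparison gives a class equation with positive weights, from which we derive (ii) in Section~\ref{S:prime}. In Section~\ref{S:cyclo} the third curve is a torus knot. The comparison then expresses the characters of the Grothendieck ring through roots of unity, which gives (i).

The closest earlier work is that of Gainutdinov and Runkel \cite{GR}, which builds on results of Cohen and Westreich \cite{CW} for Hopf algebras. They study the modified trace of the Hopf link in a factorizable category, find a simple projective object, and prove a Verlinde formula for projective objects. The material of Section~\ref{S:Hopf} up to Theorem~\ref{T:class} is a variant of theirs, and we prove it in the form we need. The idea of writing entries of the $S$-matrix as traces of rotations comes from the work of Ng and Schauenburg \cite{NS} on the semisimple case. Corollary~\ref{C:blocks} imitates Brauer's theory of blocks, and Lemma~\ref{L:nonproj} adapts the argument of Lorenz \cite{Lo} and Etingof--Ostrik \cite{EO} for the degeneracy of the Cartan matrix.

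We make no claim in positive characteristic. There, the analogue of (i) for finite symmetric categories follows from the recent construction of tensor functors to higher Verlinde categories \cite{CF,OAI}. All categories below are linear over $\C$.

\section{Finite tensor categories}\label{S:prelim}

This section fixes notation and collects the known results that we use. Our general reference is \cite{EGNO}. We suppress associativity constraints and write $V^m$ for $V^{\otimes m}$.

\subsection{Frobenius--Perron dimensions}
Let $\cC$ be a finite tensor category, with simple objects $L_i$ and projective covers $P_i$, for $i\in I$. The projective objects form an ideal, and $\cC$ is semisimple if and only if $\unit$ is projective. Let $\Gr(\cC)$ be the complexified Grothendieck ring and $K(\cC)$ the complexified split Grothendieck group of projective objects. The natural map $K(\cC)\to\Gr(\cC)$ is written $x\mapsto\bar x$.

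A \emph{character} is an algebra homomorphism $\chi\colon\Gr(\cC)\to\C$. Its value at an object $V$ is an algebraic integer with $|\chi(V)|\le\FP(V)$. The map $\FP$ is a character, it is at least $1$ on nonzero objects, and it is preserved by tensor functors. Put
\[
w_i=\FP(L_i)\FP(P_i),\qquad R=\sum_{i\in I}\FP(L_i)\,[P_i]\in K(\cC),
\]
and $w(J)=\sum_{i\in J}w_i$ for $J\subset I$. By definition $\FP(\cC)=w(I)$. We have $[V]\bar R=\FP(V)\bar R$ for every $V$. Hence every character other than $\FP$ vanishes at $\bar R$.

A tensor functor is \emph{surjective} if every object of its target is a subquotient of an image. Such a functor preserves projective objects. The center $\cZ(\cC)$ is a finite braided tensor category of dimension $\FP(\cC)^2$, and its forgetful functor is surjective. It is \emph{non-degenerate}, meaning that its M\"uger center is trivial, and it is pivotal when $\cC$ is. See \cite{EO,ENO2,Sh3}.

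\begin{lemma}\label{L:odd}
If $\FP(\cC)$ is an odd integer, then $\FP(V)\in\Z$ for all $V\in\cC$.
\end{lemma}
\begin{proof}
Let $n=\FP(\cC)$ and let $\chi$ be a Galois conjugate of the character $\FP$. Then $n=\sum_i\chi(L_i)\chi(P_i)$, and the $i$-th term has modulus at most $w_i$. So this term equals $w_i$, and
\[
\chi(L_i)=z_i\FP(L_i),\qquad \chi(P_i)=z_i^{-1}\FP(P_i),\qquad |z_i|=1 .
\]
The second equality forces $z_j=z_i^{-1}$ for every composition factor $L_j$ of $P_i$. Taking $j=i$ gives $z_i=\pm1$. If $\chi\ne\FP$, then $0=\chi(\bar R)=\sum_i z_iw_i$. This makes $n/2=\sum_{z_i=1}w_i$ an algebraic integer, which is false. So the algebraic integers $\FP(V)$ are Galois invariant.
\end{proof}

\subsection{Partial traces}
Suppose that $\cC$ is pivotal. For $f\in\End(X\otimes V)$, closing the strand $V$ on the right gives the \emph{partial trace}
\[
\tr^V(f)=(1_X\otimes\widetilde{\mathrm{ev}}_V)(f\otimes1_{V^*})(1_X\otimes\mathrm{coev}_V)\in\End(X).
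\]
For $X=\unit$ this is the categorical trace $\tr(f)$, and $\dim(V)=\tr(1_V)$. If $\cC$ is not semisimple, then $\tr$ vanishes on the endomorphisms of any projective object $P$. Otherwise $\unit$ would be a retract of $P\otimes P^*$.

\begin{lemma}\label{L:add}
Let $V'\subset V$ and $V''=V/V'$. If $f\in\End(X\otimes V)$ preserves $X\otimes V'$ and induces $f'$ on $X\otimes V'$ and $f''$ on $X\otimes V''$, then $\tr^V(f)=\tr^{V'}(f')+\tr^{V''}(f'')$.
\end{lemma}
\begin{proof}
Let $E$ be the kernel of $V\otimes V^*\to V''\otimes V'^*$. By hypothesis, the morphism $(f\otimes1)(1\otimes\mathrm{coev}_V)$ lands in $X\otimes E$. Its image under the natural map $E\to(V'\otimes V'^*)\oplus(V''\otimes V''^*)$ is the pair of analogous morphisms for $f'$ and $f''$. The restriction of $\widetilde{\mathrm{ev}}_V$ to $E$ factors through this map as the sum of the two evaluations.
\end{proof}

\subsection{Braidings and twists}
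Let $\cB$ be a pivotal finite tensor category with a braiding $c$. Write $c^2_{X,V}=c_{V,X}c_{X,V}$. The hexagon axioms give
\begin{align}
c^2_{Z,W\otimes V}&=(c_{W,Z}\otimes1_V)(1_W\otimes c^2_{Z,V})(c_{Z,W}\otimes1_V),\label{E:hex1}\\
c^2_{X\otimes W,Z}&=(1_X\otimes c_{Z,W})(c^2_{X,Z}\otimes1_W)(1_X\otimes c_{W,Z}).\label{E:hex2}
\end{align}
The \emph{twist} $\theta_X=\tr^X(c_{X,X})$ is a natural automorphism, and $\theta_{X\otimes V}=c^2_{X,V}(\theta_X\otimes\theta_V)$. We do not assume that $\cB$ is ribbon.

\begin{lemma}\label{L:Vafa}
There is an integer $m\ge1$ such that $\theta_X^m$ is unipotent for all $X\in\cB$.
\end{lemma}
\begin{proof}
By Etingof's extension of Vafa's theorem \cite{Et1}, some power $(c^2)^{m_1}$ of the squared braiding of a finite braided tensor category over $\C$ is unipotent. Let $\theta_i$ be the scalar by which $\theta$ acts on $L_i$. Then $\theta_k^{m_1}=\theta_i^{m_1}\theta_j^{m_1}$ whenever $L_k$ is a composition factor of $L_i\otimes L_j$. So the finite set $\{\theta_i^{m_1}\}\subset\C^\times$ is closed under products, and it consists of roots of unity.
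\end{proof}

Encircling a strand by a loop colored by $V$ defines a natural endomorphism $\Phi_V$ of the identity functor:
\[
(\Phi_V)_X=\tr^V(c^2_{X,V}).
\]
We omit the subscript $X$ when it is clear. By Lemma~\ref{L:add}, $\Phi_V$ depends additively on the class $[V]$. By \eqref{E:hex1}, $\Phi_{W\otimes V}=\Phi_W\Phi_V$. We thus obtain a homomorphism of commutative algebras $\Phi\colon\Gr(\cB)\to\End(\Id_\cB)$. Let $s_i(V)$ be the scalar by which $\Phi_V$ acts on $L_i$. Each $s_i$ is a character.

\subsection{Traces on the projective ideal}
Following \cite{GPV}, a \emph{right trace} on the projective ideal is a family of linear forms $\mt_P\colon\End(P)\to\C$, for $P$ projective, such that
\[
\mt_P(gf)=\mt_Q(fg)\qquad\text{and}\qquad \mt_{P\otimes V}(u)=\mt_P(\tr^V(u)).
\]
Here $Q$ is projective, $V$ is arbitrary, $f\colon P\to Q$, $g\colon Q\to P$ and $u\in\End(P\otimes V)$. We use two published results.

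\begin{theorem}\label{T:known}
Let $\cB$ be a non-degenerate braided pivotal finite tensor category.
\begin{enumerate}
\renewcommand{\labelenumi}{{\rm (\alph{enumi})}}
\item {\rm(\cite{GR,GKP2})} There is a right trace $\mt$ on the projective ideal such that the form $(f,g)\mapsto\mt_P(fg)$ on $\End(P)$ is non-degenerate for every projective $P$.
\item {\rm(\cite{Sh2,Sh3}, see also \cite{GR})} The homomorphism $\Phi\colon\Gr(\cB)\to\End(\Id_\cB)$ is injective.
\end{enumerate}
\end{theorem}

Part (b) combines the linear independence of the internal characters of simple objects \cite{Sh2} with the bijectivity of the Drinfeld map \cite{Sh3}. It implies that an element of $\Gr(\cB)$ killed by all the $s_i$ is nilpotent. Therefore \emph{every character of $\Gr(\cB)$ is one of the $s_i$}.

\subsection{Pivotal covers}\label{SS:cover}
Let $\cC$ be any finite tensor category and let $\gamma(X)=X^{**}$. By the categorical Radford formula \cite{ENO2}, $\gamma^2$ is isomorphic as a tensor functor to conjugation by an invertible object. That object has finite order, so there is a monoidal isomorphism $r\colon\Id\to\gamma^M$ for some $M\ge1$. If $\unit$ is the only invertible object, we can take $M=2$.

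Monoidal isomorphisms commute with duals, so $r_{X^{**}}=(r_X)^{**}$. Hence $\gamma$ and $r$ define an action of $\Z/M$ on $\cC$. Let $\cD$ be the equivariantization. Its objects are the pairs $(X,\varphi)$, where $\varphi\colon X\to X^{**}$ is an isomorphism whose $M$-fold iterate $X\to\gamma^M(X)$ equals $r_X$. The morphisms $\varphi$ form a pivotal structure on $\cD$; compare \cite{ENO,Sh1}. We call $\cD$ a \emph{pivotal cover} of $\cC$ of degree $M$.

The forgetful functor $U\colon\cD\to\cC$ has a two-sided adjoint $\Ind$, and $U\Ind(X)=\bigoplus_{j=0}^{M-1}\gamma^j(X)$. So $\cD$ is finite and $U$ is surjective. For a simple object $T$ of $\cD$, the multiplicity of its projective cover in $\Ind(R)$ is $\sum_i\FP(L_i)\dim\Hom(P_i,UT)=\FP(T)$. Thus $\Ind(R)$ is the element $R$ of $\cD$, and
\[
\FP(\cD)=M\FP(\cC).
\]

\section{The Hopf pairing and a class equation}\label{S:Hopf}

Here we evaluate Hopf links with projective colors and deduce a divisibility property. In this section and the next, $\cB$ is a non-degenerate braided pivotal finite tensor category, $N=\FP(\cB)$, and $\mt$ is as in Theorem~\ref{T:known}.

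\subsection{The Hopf pairing}
Let $X,Z$ be projective and $f\in\End(X)$. Naturality of $c$ and the two axioms of a right trace give
\begin{equation}\label{E:swap}
\mt_{Z\otimes X}\bigl(c^2_{Z,X}(1_Z\otimes f)\bigr)
=\mt_{X\otimes Z}\bigl((f\otimes1_Z)c^2_{X,Z}\bigr)=\mt_X(\Phi_Zf).
\end{equation}
The left side is also $\mt_Z$ of a partial trace over $X$. So \eqref{E:swap} says that either component of the Hopf link may be cut. In particular,
\[
h(X,Z)=\mt_X(\Phi_Z)
\]
defines a symmetric bilinear form on $K(\cB)$.

Decompose $X=\bigoplus_\lambda X_\lambda$ into the generalized eigenspaces of $f$. These summands are projective, and we put
\[
\langle X,f\rangle=\sum_\lambda\lambda\,[X_\lambda]\in K(\cB).
\]

\begin{lemma}\label{L:pairing}
Let $X,Z$ be projective, $f\in\End(X)$ and $V\in\cB$.
\begin{enumerate}
\renewcommand{\labelenumi}{{\rm (\alph{enumi})}}
\item $\mt_X(\Phi_Zf)=h(\langle X,f\rangle,Z)$.
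\item $h(P_i,Z\otimes V)=s_i(V)\,h(P_i,Z)$.
\item If $x\in K(\cB)$ lies in the radical of $h$, then $\bar x=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $f=\sum_\lambda\lambda\pi_\lambda+\nu$, where $\pi_\lambda$ is the projection onto $X_\lambda$ and $\nu$ is nilpotent. By cyclicity, $\mt_X(\Phi_Z\pi_\lambda)=h(X_\lambda,Z)$. By \eqref{E:swap},
\[
\mt_X(\Phi_Z\nu)=\mt_Z\bigl(\tr^X(c^2_{Z,X}(1_Z\otimes\nu))\bigr).
\]
The morphism $c^2_{Z,X}(1_Z\otimes\nu)$ preserves the filtration by the subobjects $Z\otimes\ker\nu^j$ and is zero on its layers. Its partial trace vanishes by Lemma~\ref{L:add}. This proves (a).

The algebra $\End(P_i)$ is local, so $s_i(V)$ is the only eigenvalue of $\Phi_V$ on $P_i$. Now (b) is the case $X=P_i$, $f=\Phi_V$ of (a).

If $x$ is in the radical, then (a) gives $\mt_X(\Phi_{\bar x}f)=0$ for all $X$ and $f$. By Theorem~\ref{T:known}(a), $\Phi_{\bar x}$ vanishes on projective objects, and so on all objects. Theorem~\ref{T:known}(b) then gives (c).
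\end{proof}

\subsection{The class equation}

\begin{proposition}\label{P:Y}
There is a unique $o\in I$ with $s_o=\FP$. The simple object $Y=L_o$ is projective, and $\mt_Y(1_Y)\ne0$. The endomorphism $\Phi_{\bar R}$ equals $N$ on $P_o=Y$ and $0$ on every other $P_i$.
\end{proposition}
\begin{proof}
Since $\FP$ is a character, it equals some $s_o$. Since $\bar R^2=N\bar R$, the natural endomorphism $e=\Phi_{\bar R}/N$ is idempotent. It acts on $L_i$, and hence on $P_i$, by $1$ if $s_i=\FP$ and by $0$ otherwise. For projective $P$, the morphism $(\Phi_P)_Y$ factors through the projective object $Y\otimes P\otimes P^*$. So $1_Y=e_Y$ factors through a projective object, and $Y$ is projective. Theorem~\ref{T:known}(a) gives $\mt_Y(1_Y)\neq0$. For projective $Z$ we have
\begin{equation}\label{E:hY}
h(Y,Z)=\mt_Y(1_Y)\FP(Z).
\end{equation}
If a simple object $Y'$ has the same character, then $\mt_{Y'}(1_{Y'})[Y]-\mt_Y(1_Y)[Y']$ lies in the radical of $h$. By Lemma~\ref{L:pairing}(c), $Y'\simeq Y$.
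\end{proof}

\begin{theorem}\label{T:class}
For every $V\in\cB$,
\[
\sum_{i\in I}w_i\,s_i(V)=N\dim\Hom(Y\otimes V,Y).
\]
\end{theorem}
\begin{proof}
The multiplicity of $Y$ as a summand of the projective object $Y\otimes V$ is $\dim\Hom(Y\otimes V,Y)$. So Proposition~\ref{P:Y} gives
\[
h(Y\otimes V,R)=\mt_{Y\otimes V}(\Phi_{\bar R})=N\,\mt_Y(1_Y)\dim\Hom(Y\otimes V,Y).
\]
By Lemma~\ref{L:pairing}(b) and \eqref{E:hY},
\[
h(R,Y\otimes V)=\sum_i\FP(L_i)\,s_i(V)\,h(P_i,Y)=\mt_Y(1_Y)\sum_iw_i\,s_i(V).
\]
These two numbers agree because $h$ is symmetric.
\end{proof}

\subsection{Blocks}
Let $O$ be the ring of integers of a number field containing all the $w_i$ and all the $s_i(V)$, for $V\in\cB$. Let $\fp$ be a prime of $O$ above a prime $p$, with valuation $v_\fp$. Let $A$ be a unital subring of the integral Grothendieck ring of $\cB$. Call $i,j\in I$ equivalent if $s_i(a)\equiv s_j(a)\bmod\fp$ for all $a\in A$. The equivalence classes are the \emph{$\fp$-blocks relative to $A$}.

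\begin{corollary}\label{C:blocks}
Every $\fp$-block $J$ relative to $A$ satisfies $v_\fp(w(J))\ge v_\fp(N)$.
\end{corollary}
\begin{proof}
By Theorem~\ref{T:class}, $\sum_iw_is_i(a)\in NO$ for all $a\in A\otimes_\Z O$. Distinct blocks give distinct $O$-algebra homomorphisms $A\otimes_\Z O\to O/\fp$. By the Chinese remainder theorem there is an $a$ with $s_i(a)\equiv1$ for $i\in J$ and $s_i(a)\equiv0$ for $i\notin J$, modulo $\fp$. As $k\to\infty$, the sums $\sum_iw_is_i(a^{p^k})\in NO$ converge $\fp$-adically to $w(J)$.
\end{proof}

\begin{corollary}\label{C:power}
Suppose that $\cB$ is not semisimple and that $N=p^k$ with $p$ an odd prime. Then $p$ divides $\FP(P)$ for every projective object $P$, and $k\ge3$.
\end{corollary}
\begin{proof}
By Lemma~\ref{L:odd}, the $w_i$ are positive integers. By Corollary~\ref{C:blocks}, there is only one $\fp$-block relative to the whole Grothendieck ring. So $\FP$ is congruent to the character $\dim$ attached to $\unit$, which vanishes on projective objects. In particular $p$ divides $\FP(Y)$. As $Y\not\simeq\unit$, we get $N>\FP(Y)^2\ge p^2$.
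\end{proof}

The bound is attained by the small quantum group of $\mathfrak{sl}_2$ at a root of unity of order $p$. There $Y$ is the Steinberg module.

\section{Cyclotomicity}\label{S:cyclo}

We now add a torus knot to the Hopf link. We state the results and their consequences first, and prove Theorem~\ref{T:char} in Section~\ref{SS:proofchar}.

\subsection{Characters and dimensions}

\begin{theorem}\label{T:char}
For every character $\chi$ of $\Gr(\cB)$ and every $V\in\cB$, the number $\chi(V)$ is a cyclotomic integer.
\end{theorem}

\begin{theorem}\label{T:FP}
In any finite tensor category $\cC$ over $\C$, the Frobenius--Perron dimension of every object is a cyclotomic integer. Hence so is $\FP(\cC)$.
\end{theorem}
\begin{proof}
Let $\cD$ be a pivotal cover of $\cC$ and let $\cB=\cZ(\cD)$. The forgetful functor $F\colon\cB\to\cC$ is surjective. Choose $X\in\cB$ such that every simple object of $\cC$ is a composition factor of $F(X)$. For simple objects $L,L'$ of $\cC$, the object $L'$ is a quotient of $L'\otimes L^*\otimes L$. So all entries of the integer matrix $\bigl([F(X)\otimes L:L']\bigr)_{L,L'}$ are positive.

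The vector $(\FP(L))_L$ is a positive eigenvector of this matrix, with eigenvalue $\FP(X)$. By the Perron--Frobenius theorem, this eigenspace is a line. Since the coordinate at $\unit$ is $1$, all the coordinates lie in $\Q(\FP(X))$. This field is contained in a cyclotomic field by Theorem~\ref{T:char}.
\end{proof}

Calegari, Morrison and Snyder \cite{CMS} determined the real cyclotomic integers in the interval $(2,76/33)$ which are largest in absolute value among their conjugates. There are exactly five. Since a Frobenius--Perron dimension dominates its conjugates, their gap theorem for fusion categories extends as follows.

\begin{corollary}
If an object $V$ of a finite tensor category over $\C$ satisfies $2<\FP(V)<76/33$, then $\FP(V)$ is one of
\[
\frac{\sqrt7+\sqrt3}{2},\qquad\sqrt5,\qquad1+2\cos\frac{2\pi}{7},\qquad\frac{1+\sqrt5}{\sqrt2},\qquad\frac{1+\sqrt{13}}{2}.
\]
\end{corollary}

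\subsection{A torus knot in the complement of the Hopf link}
Let $V\in\cB$ be simple, and regard $\theta_V$ as a scalar. For $m\ge1$ and $X\in\cB$, put
\[
\delta_m=c_{V,V^{m-1}}\in\End(V^m),\qquad
\beta=(1_X\otimes\delta_m)(c^2_{X,V}\otimes1_{V^{m-1}})\in\End(X\otimes V^m).
\]
The closure of the braid $\beta$, together with its axis, is a Hopf link with an $(m,1)$ curve on the torus between the two components. The next lemma exchanges the roles of these components.

\begin{lemma}\label{L:torus}
For projective objects $X$ and $Z$,
\[
\mt_{X\otimes V^m}(\Phi_Z\,\beta)=\theta_V^{m-1}\,\mt_{Z\otimes V}\bigl(\Phi_X\,(c^2_{Z,V})^m\bigr).
\]
\end{lemma}
\begin{proof}
Put $b=c^2_{Z,V}$ and $\omega_m=c^2_{Z,V^m}(1_Z\otimes\delta_m)$. We first show that
\begin{equation}\label{E:omega}
\tr^{V^{m-1}}(\omega_m)=\theta_V^{m-1}b^m .
\end{equation}
This is clear for $m=1$. Let $m\ge2$ and $W=V^{m-1}$. By \eqref{E:hex1} and naturality of $c_{Z\otimes V,W}=(c_{Z,W}\otimes1)(1\otimes c_{V,W})$,
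\begin{align*}
\omega_m&=(c_{W,Z}\otimes1_V)(1_W\otimes b)\,c_{Z\otimes V,W}\\
&=(c^2_{Z,W}\otimes1_V)(1_Z\otimes\delta_m)(b\otimes1_W).
\end{align*}
Since $\delta_m=(1\otimes c_{V,V})(\delta_{m-1}\otimes1_V)$, the last strand takes part in a single crossing of this expression. Closing it gives
\[
\tr^V(\omega_m)=\theta_V\,\omega_{m-1}(b\otimes1_{V^{m-2}}).
\]
Now \eqref{E:omega} follows by induction.

The left side of the lemma equals $\mt_{X\otimes V^m\otimes Z}\bigl(c^2_{X\otimes V^m,Z}(\beta\otimes1_Z)\bigr)$. We conjugate by $\kappa=1_X\otimes c_{Z,V^m}$. By \eqref{E:hex2} and naturality,
\begin{align*}
\kappa^{-1}c^2_{X\otimes V^m,Z}\,\kappa&=(c^2_{X,Z}\otimes1_{V^m})(1_X\otimes c^2_{Z,V^m}),\\
\kappa^{-1}(\beta\otimes1_Z)\,\kappa&=(1_{X\otimes Z}\otimes\delta_m)(a\otimes1_{V^{m-1}}),
\end{align*}
where $a=(1_X\otimes c_{Z,V})^{-1}(c^2_{X,V}\otimes1_Z)(1_X\otimes c_{Z,V})$. Closing the last $m-1$ strands and using \eqref{E:omega}, we find that the left side equals
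\begin{equation}\label{E:three}
\theta_V^{m-1}\,\mt_{X\otimes Z\otimes V}\bigl((c^2_{X,Z}\otimes1_V)(1_X\otimes b^m)\,a\bigr).
\end{equation}
The standard generators $g_1,g_2$ of the braid group on three strands satisfy $g_2^{-1}g_1^2g_2\cdot g_1^2=g_1g_2^2g_1$. With \eqref{E:hex1}, this says that $a\,(c^2_{X,Z}\otimes1_V)=c^2_{X,Z\otimes V}$. By cyclicity, \eqref{E:three} equals
\[
\theta_V^{m-1}\,\mt_{X\otimes Z\otimes V}\bigl(c^2_{X,Z\otimes V}(1_X\otimes b^m)\bigr).
\]
We conclude by applying \eqref{E:swap} to the projective objects $X$ and $Z\otimes V$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:char}}\label{SS:proofchar}
We may assume that $V$ is simple and that $\chi=s_i$. Choose $m$ as in Lemma~\ref{L:Vafa}, so that $\theta_V^m=1$. Take $X=P_i$.

The $m$-th power of the braid $\beta$ is the full twist on $m+1$ strands. Therefore
\[
\beta^m=\theta_{X\otimes V^m}\,(\theta_X\otimes\theta_V^{\otimes m})^{-1}.
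\]
The two factors commute, so the eigenvalues of $\beta$ are roots of unity. Hence $x=\langle X\otimes V^m,\beta\rangle$ is a combination of the $[P_j]$ with cyclotomic coefficients.

For projective $Z$, the morphism $c^2_{Z,V}=\theta_{Z\otimes V}(\theta_Z\otimes\theta_V)^{-1}$ is also a product of commuting factors, and its $m$-th power is unipotent. Apply Lemma~\ref{L:pairing}(a) to both sides of Lemma~\ref{L:torus}, and then Lemma~\ref{L:pairing}(b). We get
\[
h(x,Z)=\theta_V^{-1}\,h(Z\otimes V,P_i)=\theta_V^{-1}s_i(V)\,h(P_i,Z).
\]
This holds for all $Z$, so Lemma~\ref{L:pairing}(c) gives
\[
s_i(V)\,[P_i]=\theta_V\,\bar x\qquad\text{in }\Gr(\cB).
\]
The coefficient of $[L_i]$ in $[P_i]$ is a positive integer. Thus the algebraic integer $s_i(V)$ lies in a cyclotomic field.\qed

\section{The case of prime dimension}\label{S:prime}

This last section proves statement (ii) of the introduction. For a pivotal category of odd prime dimension, it follows by applying Corollary~\ref{C:power} to the center. In general we must pass to a pivotal cover and control the factor $2$ that this introduces.

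\begin{theorem}\label{T:prime}
Let $\cC$ be a finite tensor category over $\C$ whose Frobenius--Perron dimension is a prime $p$. Then $\cC$ is semisimple, and $\cC\simeq\mathrm{Vec}_{\Z/p}^\omega$ for some $3$-cocycle $\omega$.
\end{theorem}

The category of modules of a finite-dimensional quasi-Hopf algebra $H$ has dimension $\dim H$, and it determines $H$ up to twist. This gives the following.

\begin{corollary}
A quasi-Hopf algebra of prime dimension $p$ over $\C$ is semisimple. It is twist equivalent to the algebra of functions on $\Z/p$, with associator given by a $3$-cocycle.
\end{corollary}

\subsection{Reduction to a double cover}
For fusion categories, Theorem~\ref{T:prime} is \cite[Corollary~8.30]{ENO}. So we assume from now on that $\cC$ is \emph{not} semisimple and has dimension $p$, and we seek a contradiction.

In characteristic zero $\Ext^1(\unit,\unit)=0$ \cite[Section~4.4]{EGNO}, so $\cC$ has a simple object other than $\unit$. The projective cover of $\unit$ has length at least $2$. Hence $p\ge3$, and Lemma~\ref{L:odd} shows that all objects of $\cC$ have integer dimension.

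The invertible objects span a tensor subcategory, whose dimension is their number. The dimension of a tensor subcategory divides that of $\cC$ \cite{EO}, so this number is $1$ or $p$. In the second case, $\sum_iw_i=p$ would force all the $P_i$ to be simple. So $\unit$ is the only invertible object.

By Section~\ref{SS:cover}, $\cC$ has a pivotal cover $\cD$ of degree $2$. Put $\cB=\cZ(\cD)$, so that $N=4p^2$. From here on, $I$, $L_i$, $w_i$, $s_i$ and $Y=L_o$ refer to $\cB$. The surjective functor $\cB\to\cC$ shows that $\cB$ is not semisimple and that its objects have integer dimension.

The object $\sigma=(\unit,-1)$ of $\cD$ is invertible of order $2$, and $\sigma\otimes(X,\varphi)=(X,-\varphi)=(X,\varphi)\otimes\sigma$. The identity maps of the underlying objects form a half-braiding on $\sigma$. We thus regard $\sigma$ as an object of $\cB$, with $c_{\sigma,\sigma}=1$. Define an involution $i\mapsto i'$ of $I$ by $L_{i'}=\sigma\otimes L_i$. Then $w_{i'}=w_i$.

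\begin{lemma}\label{L:even}
If $J\subset I$ is stable under $i\mapsto i'$, then $w(J)$ is even.
\end{lemma}
\begin{proof}
It suffices to show that $\FP(L_i)$ is even when $i'=i$. In that case the class of $L_i$ in $\Gr(\cD)$ is fixed by $\sigma$. So it is enough to show that a simple object $T$ of $\cD$ with $\sigma\otimes T\simeq T$ has even dimension.

The object $T$ is a quotient of $\Ind(S)$ for some simple $S\in\cC$, and $U\Ind(S)=S\oplus S^{**}$. If $UT$ were simple, an isomorphism between $T=(UT,\varphi)$ and $(UT,-\varphi)$ would be a scalar, giving $\varphi=-\varphi$. Hence $UT\simeq S\oplus S^{**}$ and $\FP(T)=2\FP(S)$.
\end{proof}

\subsection{The characters that are trivial on $\sigma$}
As $\sigma$ has order $2$, each $s_i(\sigma)$ is $\pm1$. Let
\[
I^+=\{i\in I\mid s_i(\sigma)=1\}.
\]
This set contains $o$.

\begin{lemma}\label{L:half}
We have $w(I^+)=2p^2$ and $o'\neq o$.
\end{lemma}
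\begin{proof}
We have $\Phi_\sigma^2=1$, and $\Phi_\sigma\neq1$ by Theorem~\ref{T:known}(b). So $s_i(\sigma)=-1$ for some $i$, that is, $w(I^+)<N$. Theorem~\ref{T:class} for $V=\sigma$ reads
\[
2w(I^+)-N=N\dim\Hom(Y\otimes\sigma,Y).
\]
The left side is less than $N$, so both sides vanish.
\end{proof}

\begin{lemma}\label{L:nonproj}
There is $j\in I^+$ such that $s_j$ vanishes on all projective objects.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:add}, the formula $\ell(V)=\tr(\theta_V)$ defines a linear form on $\Gr(\cB)$. Since $\cB$ is not semisimple, $\ell$ vanishes on the ideal $\mathcal P$ spanned by the classes of projective objects. We have $\ell(\unit)=1$. From $c_{\sigma,\sigma}=1$ we get $\theta_\sigma=\dim(\sigma)$, and so $\ell(\sigma)=\dim(\sigma)^2=1$. Therefore $1+[\sigma]\notin\mathcal P$.

Since $(1+[\sigma])(1-[\sigma])=0$, it follows that $\mathcal P$ and $1-[\sigma]$ generate a proper ideal of $\Gr(\cB)$. Some character vanishes on this ideal, and every character is one of the $s_j$.
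\end{proof}

\subsection{Proof of Theorem~\ref{T:prime}}
Write $c^2_{X,\sigma}=\varepsilon_X\otimes1_\sigma$. Then $\varepsilon$ is a monoidal automorphism of the identity functor, and $\varepsilon^2=1$. Its eigenspaces define a grading $\cB=\cB_0\oplus\cB_1$, with $\sigma\in\cB_0$. For $V\in\cB_0$, formula \eqref{E:hex2} gives $c^2_{\sigma\otimes L_i,V}=1_\sigma\otimes c^2_{L_i,V}$. Hence
\begin{equation}\label{E:shift}
s_{i'}(V)=s_i(V)\qquad\text{for all }i\in I\text{ and }V\in\cB_0 .
\end{equation}

Fix a prime $\fp$ above $p$. Let $J$ be the $\fp$-block of $o$ relative to the integral Grothendieck ring of $\cB_0$. Since $\sigma\in\cB_0$ and $p$ is odd, $J\subset I^+$. By Corollary~\ref{C:blocks}, the positive integer $w(J)$ is divisible by $p^2$. By \eqref{E:shift} and Lemma~\ref{L:even}, it is also even. As $w(I^+)=2p^2$, we conclude that $J=I^+$.

Let $j\in I^+$ be as in Lemma~\ref{L:nonproj}, and put $y=\FP(Y)$. The object $Y\otimes Y$ is projective and lies in $\cB_0$. Since $j$ and $o$ are in the same block,
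\[
y^2=s_o(Y\otimes Y)\equiv s_j(Y\otimes Y)=0\pmod\fp .
\]
So $p$ divides $y$. The distinct elements $o$ and $o'$ of $I^+$ then have total weight $2y^2\ge2p^2=w(I^+)$. This forces $I^+=\{o,o'\}$, and $j$ is one of these two elements. By \eqref{E:shift}, $s_j(Y\otimes Y)=y^2\ne0$. This contradicts the choice of $j$, so $\cC$ is semisimple.\qed

\end{document}
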